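\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ggo}{\mathfrak g}
\newcommand{\kg}{\mathfrak k}
\newcommand{\slg}{\mathfrak{sl}}
\newcommand{\aff}{\mathfrak{aff}}
\newcommand{\nul}{\mathcal N}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dif}{\mathrm d}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\title{Quasihomogeneous metrics on closed manifolds}
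\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract.} We show that a closed pseudo-Riemannian manifold can be locally homogeneous on a dense open set without being locally homogeneous. Thus the open dense orbit of local isometries in Gromov's theorem may be a proper subset, even for real-analytic metrics. The examples come from doubling an incomplete flat torsion-free connection on a solvable Lie algebra. We also obtain an example of the same kind, in dimension eight, among torsion-free connections with a parallel volume form.

\smallbreak\noindent\textbf{MSC.} 53C50, 53C30, 53B05, 22E40.

\section{Introduction}

A pseudo-Riemannian manifold is \emph{locally homogeneous} if any two of its points are related by a local isometry. It is \emph{quasihomogeneous} if this holds for the points of a dense open subset. The same terms are used for affine connections. The second notion comes from the open-dense orbit theorem of M.~Gromov \cite{Gr,DG}: for a smooth rigid geometric structure of algebraic type, such as a metric or a connection, a dense orbit of the pseudogroup of local automorphisms is open.

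Gromov raised the question of whether this orbit can have a non-empty complement \cite[\S 7.3.C]{Gr}. We consider the following form of it, which asks for the strongest conclusion under the hypothesis of his theorem:
\begin{quote}
\emph{Is every closed quasihomogeneous pseudo-Riemannian manifold locally homogeneous?}
\end{quote}
The answer is yes for Riemannian metrics. It is also yes for real-analytic Lorentzian $3$-manifolds, by a theorem of S.~Dumitrescu \cite{Du}, of which Dumitrescu and K.~Melnick proved a local version \cite{DM}. In \cite{Fr}, C.~Frances gave further criteria, and proved that a smooth closed Lorentzian $3$-manifold whose isometry group has a dense orbit is locally homogeneous.

In the other direction, non-compact examples are easy to find. The metric $2\,\dif x\,\dif y+2\,\dif p\,\dif q+x^4\dif p^2$ on $\RR^4$ is homogeneous on $\{x\neq0\}$, and its curvature vanishes exactly where $x=0$. The closest compact examples we know are those of Dumitrescu and A.~Guillot \cite{DGu}, who found real-analytic connections on $2$-dimensional tori which are quasihomogeneous but not locally homogeneous. A metric, unlike a general connection, determines a parallel volume density. To our knowledge, no closed example with a parallel volume was known in any dimension.

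Our purpose is to answer the question in the negative. For all $r,s\geq149$ we construct a closed connected real-analytic manifold of signature $(r,s)$ on which one orbit of the local isometries is the complement of a non-empty submanifold of codimension two (Theorem \ref{main}). We do not settle the variant of Gromov's question in which the group of \emph{global} isometries is required to have a dense orbit.

One step of the method is a loose variant of a doubling construction of A.~Andrada \cite{An}. There, a flat torsion-free connection on a Lie algebra defines a representation on a second copy of that algebra, and the two copies become complementary null subspaces for a neutral metric on their sum. The incomplete connections on $\aff(\RR)$ lead in this way to incomplete metrics on $4$-dimensional Lie groups. Now an incomplete flat connection describes an affine action with an open orbit that has a boundary, and the doubling still makes sense along this boundary. We look for a compact quotient which meets it.

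In \S 3 we set up a doubling for this purpose. Where \cite{An} has a parallel symplectic form, we have an invariant volume form which need not be parallel, and the second copy is enlarged to a group with a cocompact lattice. We also show how to perturb the metric so that its curvature detects the boundary.

In \S 4 we exhibit the flat connection. It lives on a solvable Lie algebra of dimension $8$, and it gives rise to a closed manifold $N$ which meets both the open orbit and its boundary.

In \S 5 we show that $N$ carries a torsion-free connection with a parallel volume form which is quasihomogeneous but not locally homogeneous. The metrics are obtained in \S 6. Everything is explicit, and is built from the following objects, where $x\in\CC$ and $\sigma,t\in\RR$:
\begin{enumerate}
\item[(i)] the polynomial $\Delta=\sigma^2+|x|^2t$;
\item[(ii)] the vector field $|x|^2\partial_\sigma-2\sigma\,\partial_t$, which preserves $\Delta$ and is tangent to $\{x=0\}$;
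\item[(iii)] the region $\{\Delta>0,\ t>0\}$, which is a $2$-sphere modulo two commuting dilations.
\end{enumerate}
The exceptional submanifold lies over the two poles of this sphere.

\section{Preliminaries}

All manifolds, tensors and connections will be real-analytic, and a closed manifold is a compact one without boundary. We use the convention $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and products of $1$-forms are symmetric products.

The \emph{nullity space} of a pseudo-Riemannian manifold $P$ at a point $m$ is
\[ \nul_m=\{Z\in T_mP:\ R(Z,\cdot)=0\}. \]
Its dimension is preserved by local isometries. It is also an upper semicontinuous function of $m$, because $\nul_m$ is the kernel of a linear map depending continuously on $m$.

Let $K$ be a Lie group acting by affine transformations on a vector space $V$, simply transitively on an open subset $U$. The standard connection of $V$ then becomes a left-invariant flat torsion-free connection on $K\cong U$, that is, a flat torsion-free connection on the Lie algebra $\kg$. If $U\neq V$, this connection is incomplete. For instance, the transformations
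\begin{equation}\label{affR}
(x,y)\longmapsto(\tau x,\ \tau^{-1}y+\varepsilon),\qquad \tau>0,\ \varepsilon\in\RR,
\end{equation}
act simply transitively on the half-plane $x>0$. In the invariant frame $e_1=-x\partial_x$, $e_2=x^{-1}\partial_y$ we have
\[ [e_1,e_2]=e_2,\qquad \nabla_{e_1}e_1=-e_1,\qquad \nabla_{e_1}e_2=e_2,\qquad \nabla_{e_2}=0 . \]
This is the connection $\nabla^1$ on $\aff(\RR)$ of \cite[Proposition 4.4]{An}.

We will need two classical arithmetic facts (see \cite{PR} and \cite[\S 6.8]{Mo}). First, for every $m\geq2$ there is a central division algebra $\mathcal D$ of degree $m$ over $\QQ$ such that $\mathcal D\otimes\RR$ is isomorphic to the matrix algebra $M_m(\RR)$. Second, if $\mathcal O$ is an order in such an algebra, then the group $\mathcal O^1$ of its elements of reduced norm one is a cocompact lattice in $\SL(m,\RR)$.

Let us set
\[ G_m=\SL(m,\RR)\ltimes M_m(\RR), \]
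where $\SL(m,\RR)$ acts on the additive group $M_m(\RR)$ by left multiplication. The order $\mathcal O$ is a lattice in $M_m(\RR)$, and it is stable under left multiplication by $\mathcal O^1$. Hence $\mathcal O^1\ltimes\mathcal O$ is discrete and cocompact in $G_m$, and we obtain:

\begin{lem}\label{lattice}
For every $m\geq2$, the group $G_m$ has a cocompact lattice.
\end{lem}

\section{Doubles of flat connections}

Let $V=\RR^n$. We denote by $\xi$ a point of $V$, and by $L_k$ the linear part of an affine transformation $k$.

\begin{defi}
A \emph{flat datum} on $V$ is a triple $(K,Y,\psi)$, where $K$ is a group of orientation-preserving affine transformations of $V$, $Y$ is a connected $K$-invariant open subset, and $\psi$ is a positive function on $Y$ such that
\[ \psi(k\xi)=(\det L_k)^{1/n}\,\psi(\xi)\qquad\text{for all }k\in K,\ \xi\in Y. \]
\end{defi}

The last condition says that $K$ preserves the volume form $\psi^{-n}\,\dif\xi_1\wedge\dots\wedge\dif\xi_n$. A flat datum determines a representation $\rho:K\to\SL(n,\RR)$ and a $V$-valued coframe $\theta$ on $Y$, given by
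\[ \rho(k)=(\det L_k)^{-1/n}L_k,\qquad \theta=\psi^{-1}\dif\xi . \]
They are related by
\begin{equation}\label{equiv}
k^*\theta=\rho(k)\,\theta\qquad\text{for all }k\in K.
\end{equation}

Pairing $\theta$ with the standard coframe of $V^*$ gives a neutral metric on $Y\times V^*$ for which both factors are null. By (\ref{equiv}), it is invariant under $K\ltimes V^*$, where $K$ acts on $V^*$ by the dual of $\rho$. When $\psi=1$, this is the Riemann extension \cite{PW} of the flat connection. For the group (\ref{affR}), its restriction to the open orbit is the double that \cite[Theorem 3.5]{An} associates with $\nabla^1$ and the zero connection.

To make the second factor compact, we would need a lattice in $V^*$ preserved by a suitable subgroup of $K$. We avoid this requirement by using a larger fibre. It contains $n$ copies of $V$ and $n+1$ copies of $V^*$, so that exactly one copy of $V^*$ is left to be paired with $\theta$. Let
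\[ G=G_n\times G_{n+1}, \]
with Lie algebra $\ggo$, and let $\iota:\SL(n,\RR)\to G$ be the homomorphism
\[ \iota(A)=\left(A,\begin{pmatrix}(A^{T})^{-1}&0\\0&1\end{pmatrix}\right)\in\SL(n,\RR)\times\SL(n+1,\RR)\subset G. \]
The group $\SL(n,\RR)$ acts on $W=V\oplus\ggo$, in the standard way on $V$ and by $\Ad\circ\,\iota$ on $\ggo$. Note that $\dim W=4n^2+5n$.

\begin{lem}\label{module}
If $n$ is even, then $W$ carries an $\SL(n,\RR)$-invariant inner product $\langle\cdot,\cdot\rangle$ of neutral signature.
\end{lem}

\begin{proof}
Each column of $M_n(\RR)$ is a copy of the module $V$, and each column of $M_{n+1}(\RR)$ is a copy of $V^*\oplus\RR$. Therefore
\[ W\cong V^{\oplus(n+1)}\oplus(V^*)^{\oplus(n+1)}\oplus\slg(n,\RR)\oplus\slg(n+1,\RR)\oplus\RR^{n+1}, \]
with the trivial action on the last summand. We declare the first two summands to be null and pair them by duality. On the remaining three, which we take orthogonal to each other and to the first two, we use respectively $-\tr(SS')$, $\tr(SS')$ and any inner product of signature $(\frac n2,\frac n2+1)$. The resulting form is invariant and non-degenerate.

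For the form $\tr(SS')$ on $\slg(m,\RR)$, the number of positive directions exceeds the number of negative ones by $m-1$. The excess on $W$ is thus $-(n-1)+n-1=0$.
\end{proof}

\begin{thm}\label{double}
Let $(K,Y,\psi)$ be a flat datum on $\RR^n$, with $n$ even. Then $Y\times G$ carries a neutral metric $g_0$ which is invariant under the following action of $K\times G$:
\begin{equation}\label{action}
(k,\gamma_0)\cdot(\xi,\gamma)=\bigl(k\xi,\ \iota(\rho(k))\,\gamma\,\gamma_0^{-1}\bigr).
\end{equation}
If $K$ is transitive on $U\subset Y$, then $K\times G$ is transitive on $U\times G$.
\end{thm}

\begin{proof}
Let $\varpi$ be the right-invariant Maurer--Cartan form of $G$. Then $\Theta=(\theta,\varpi)$ is a $W$-valued coframe on $Y\times G$, and we define
\[ g_0=\langle\Theta,\Theta\rangle \]
by means of Lemma \ref{module}. Right translations preserve $\varpi$, and left translation by $\gamma_1$ pulls it back to $\Ad(\gamma_1)\varpi$. Together with (\ref{equiv}), this gives $(k,\gamma_0)^*\Theta=\rho(k)\cdot\Theta$. Hence $g_0$ is invariant. The last assertion is clear from (\ref{action}).
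\end{proof}

The metric $g_0$ could have more local isometries than those in (\ref{action}). The next result lets us avoid computing them: adding a plane-fronted wave makes the boundary of the open orbit visible in the curvature.

\begin{prop}\label{wave}
Let $(P,g_0)$ be a connected pseudo-Riemannian manifold. Let $H$ be a group acting isometrically on $P$, with a dense open orbit $P'$ whose complement $D$ is not empty. Suppose that $F$ is a function on $P$, not identically zero, such that:
\begin{enumerate}
\item[(i)] $F\circ h=c(h)^2F$ for all $h\in H$, where $c:H\to\RR_{>0}$ is a homomorphism;
\item[(ii)] the $2$-jet of $F$ vanishes at every point of $D$.
\end{enumerate}
Consider on $P\times\RR^2$ the metric
\[ g=g_0+2\,\dif p\,\dif q+F\,\dif p^2 . \]
Then the translations of $\RR^2$ and the maps $(m,p,q)\mapsto(hm,\,c(h)^{-1}p,\,c(h)q)$ are isometries of $g$, and they generate a group which is transitive on $P'\times\RR^2$. The nullity space of $g$ has strictly larger dimension at the points of $D\times\RR^2$ than at the points of $P'\times\RR^2$.
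\end{prop}

\begin{proof}
The assertions about isometries follow from (i). Let $\nabla^0$, $R^0$ and $\nul^0$ be the Levi-Civita connection, curvature and nullity of $g_0$; gradients and Hessians will be taken with respect to $g_0$. For vector fields $X,X'$ on $P$, the Koszul formula gives
\[ \nabla_XX'=\nabla^0_XX',\qquad \nabla_X\partial_p=\nabla_{\partial_p}X=\tfrac12X(F)\,\partial_q,\qquad \nabla_{\partial_p}\partial_p=-\tfrac12\grad F, \]
and $\partial_q$ is parallel. Consequently $\partial_q$ lies in the nullity space, and
\begin{equation}\label{curv}
\begin{aligned}
R(X,X')X''&=R^0(X,X')X'', & R(X,X')\partial_p&=0,\\
R(X,\partial_p)X'&=\tfrac12\Hess F(X,X')\,\partial_q,\quad & R(X,\partial_p)\partial_p&=-\tfrac12\nabla^0_X\grad F.
\end{aligned}
\end{equation}

We claim that $\Hess F$ is non-zero at every point of $P'$. If it vanished at one such point, it would vanish on all of $P'$ by (i), and then on $P$ by density. So $\dif F$ would be parallel. Since $F$ and $\dif F$ vanish on $D$ and $P$ is connected, we would get $F\equiv0$, a contradiction.

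Let $\nu$ be the constant dimension of $\nul^0$ on $P'$. By semicontinuity, $\dim\nul^0\geq\nu$ on $D$. At a point of $D\times\RR^2$ we have $\Hess F=0$, so (\ref{curv}) gives $\nul=\nul^0\oplus\RR^2$. There $\dim\nul\geq\nu+2$.

At a point of $P'\times\RR^2$, let $Z=X+\alpha\partial_p+\beta\partial_q$ belong to $\nul$. For all $X',X''$ tangent to $P$ we have
\[ 0=R(Z,X')X''=R^0(X,X')X''-\tfrac{\alpha}{2}\Hess F(X',X'')\,\partial_q . \]
Thus $X\in\nul^0$, and $\alpha=0$ by the claim. There $\dim\nul\leq\nu+1$.
\end{proof}

\section{A flat torsion-free connection in dimension eight}

From now on, $V=\CC\times\RR\times\CC\times\RR\times\CC\cong\RR^8$, with linear coordinates $(x,a,u,b,v)$. We set
\[ \sigma=a+\re(x\bar u),\qquad t=b-|u|^2,\qquad \Delta=\sigma^2+|x|^2t . \]
Then $(x,\sigma,t,u,v)$ is a second global system of coordinates on $V$. In it we define three families of transformations:
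\begin{equation}\label{group}
\begin{aligned}
d_{\tau,\mu}(x,\sigma,t,u,v)&=\bigl(\tau x,\ |\tau|\mu\,\sigma,\ \mu^2t,\ \tfrac{\tau}{|\tau|}\mu u,\ \mu^{-1}v\bigr),\\
e_\varepsilon(x,\sigma,t,u,v)&=\bigl(x,\ \sigma+\varepsilon|x|^2,\ t-2\varepsilon\sigma-\varepsilon^2|x|^2,\ u+\varepsilon x,\ v\bigr),\\
n_{h,l}(x,\sigma,t,u,v)&=\bigl(x,\ \sigma,\ t,\ u+h,\ v+l\bigr).
\end{aligned}
\end{equation}
Here $\tau\in\CC^*$, $\mu>0$, $\varepsilon\in\RR$ and $h,l\in\CC$. The $e_\varepsilon$ form a one-parameter group which commutes with the $n_{h,l}$, and
\[ d_{\tau,\mu}\,e_\varepsilon\,d_{\tau,\mu}^{-1}=e_{\mu\varepsilon/|\tau|},\qquad d_{\tau,\mu}\,n_{h,l}\,d_{\tau,\mu}^{-1}=n_{\tau\mu h/|\tau|,\ l/\mu}. \]
The products $n_{h,l}\,e_\varepsilon\,d_{\tau,\mu}$ therefore form a connected solvable Lie group
\[ K\cong(\CC^*\times\RR_{>0})\ltimes(\RR\times\CC^2) \]
of dimension $8$. Finally, let
\[ Y=\{\Delta>0\},\qquad U=\{\Delta>0,\ x\neq0\}. \]

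\begin{prop}\label{datum}
The triple $(K,Y,\Delta^{3/16})$ is a flat datum on $V$. The group $K$ acts simply transitively on $U$, which is open and dense in $Y$. The complement $Y\setminus U=\{x=0,\ \sigma\neq0\}$ is a submanifold of codimension two.
\end{prop}

\begin{proof}
Substituting $a=\sigma-\re(x\bar u)$ and $b=t+|u|^2$ into (\ref{group}), we find the expressions of the generators in linear coordinates:
\begin{align*}
d_{\tau,\mu}(x,a,u,b,v)&=\bigl(\tau x,\ |\tau|\mu\,a,\ \tfrac{\tau}{|\tau|}\mu u,\ \mu^2b,\ \mu^{-1}v\bigr),\\
e_\varepsilon(x,a,u,b,v)&=\bigl(x,\ a,\ u+\varepsilon x,\ b-2\varepsilon a,\ v\bigr),\\
n_{h,l}(x,a,u,b,v)&=\bigl(x,\ a-\re(x\bar h),\ u+h,\ b+2\re(u\bar h)+|h|^2,\ v+l\bigr).
\end{align*}
So $K$ acts by affine transformations. The linear parts of $e_\varepsilon$ and $n_{h,l}$ are unipotent, while the real determinant of $d_{\tau,\mu}$ is
\[ |\tau|^2\cdot|\tau|\mu\cdot\mu^2\cdot\mu^2\cdot\mu^{-2}=(|\tau|\mu)^3 . \]
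By (\ref{group}), $\Delta$ is invariant under $e_\varepsilon$ and $n_{h,l}$, and $d_{\tau,\mu}$ multiplies it by $(|\tau|\mu)^2$. Hence
\begin{equation}\label{weight}
\Delta\circ k=(\det L_k)^{2/3}\,\Delta\qquad\text{for all }k\in K.
\end{equation}
It follows that $Y$ is invariant and that $\Delta^{3/16}\circ k=(\det L_k)^{1/8}\Delta^{3/16}$.

Let $o$ be the point with $(x,\sigma,t,u,v)=(1,0,1,0,0)$. In these coordinates,
\[ n_{h,l}\,e_\varepsilon\,d_{\tau,\mu}(o)=\bigl(\tau,\ \varepsilon|\tau|^2,\ \mu^2-\varepsilon^2|\tau|^2,\ \varepsilon\tau+h,\ l\bigr), \]
and $\Delta=|\tau|^2\mu^2$ at this point. Thus the orbit of $o$ lies in $U$. Conversely, each point of $U$ is obtained exactly once, with
\[ \tau=x,\qquad \varepsilon=\sigma/|x|^2,\qquad \mu=\sqrt\Delta/|x|,\qquad h=u-\varepsilon x,\qquad l=v . \]
The description of $Y\setminus U$ is immediate. In particular $U$ is dense in $Y$, and $Y$ is connected because $U$ is.
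\end{proof}

We have obtained an incomplete flat torsion-free connection on the Lie algebra of $K$. Its useful feature is that a discrete subgroup of $K$ acts cocompactly on an open set which meets $Y\setminus U$. This set is
\[ \Omega=\{\Delta>0,\ t>0\}=\{t>0,\ (x,\sigma)\neq(0,0)\}. \]

Let $\lambda=\frac12(3+\sqrt5)$, a unit whose Galois conjugate is $\lambda^{-1}$. The two real embeddings of $\QQ(\sqrt5)$ map $\ZZ[\lambda]$ onto a lattice $\Lambda_0\subset\RR^2$, and $\operatorname{diag}(\lambda,\lambda^{-1})\,\Lambda_0=\Lambda_0$. Put $\Lambda=\Lambda_0+i\Lambda_0\subset\CC^2$. Then
\[ \Pi=\{\,n_{h,l}\,d_{\lambda^j,\lambda^{j'}}:\ (h,l)\in\Lambda,\ j,j'\in\ZZ\,\}\cong\ZZ^2\ltimes\Lambda \]
is a subgroup of $K$ which preserves $\Omega$.

\begin{prop}\label{quotient}
The group $\Pi$ acts freely and properly discontinuously on $\Omega$. The quotient $N=\Pi\backslash\Omega$ is a closed connected $8$-manifold, which is a $T^4$-bundle over $S^2\times T^2$. The image of $\{x=0\}$ in $N$ is the preimage of two points of $S^2$.
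\end{prop}

\begin{proof}
Write $\Omega=\Omega_0\times\CC^2$, where $\Omega_0$ has coordinates $(x,\sigma,t)$ and $\CC^2$ has coordinates $(u,v)$. Let $S^2$ be the unit sphere in $\CC\times\RR$. Since $\Delta=|x\sqrt t|^2+\sigma^2$, the map
\[ (x,\sigma,t)\longmapsto\left(\frac{(x\sqrt t,\ \sigma)}{\sqrt\Delta},\ \log t,\ \log\Delta\right) \]
is a diffeomorphism from $\Omega_0$ onto $S^2\times\RR^2$. The set $\{x=0\}$ corresponds to the poles $(0,\pm1)$.

For $\tau>0$, the transformation $d_{\tau,\mu}$ multiplies each of $x\sqrt t$, $\sigma$ and $\sqrt\Delta$ by $\tau\mu$, so it acts trivially on the factor $S^2$. On $\RR^2$, the elements $d_{\lambda,1}$ and $d_{1,\lambda}$ act as the translations by the independent vectors $(0,2\log\lambda)$ and $(2\log\lambda,2\log\lambda)$. Hence $\Pi/\Lambda\cong\ZZ^2$ acts freely and properly discontinuously on $\Omega_0$, with quotient $S^2\times T^2$. The normal subgroup $\Lambda$ acts trivially on $\Omega_0$, and as a lattice of translations on each fibre $\CC^2$. The proposition follows.
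\end{proof}

\begin{rems}
(i) The flow $e_\varepsilon$ does not preserve $\Omega$. Its elements induce only local transformations of $N$, and that is all we need.

\smallbreak\noindent(ii) W.~Goldman and M.~Hirsch \cite{GH} proved that the affine holonomy group of a closed flat manifold with a parallel volume form has a transitive algebraic hull. Since $\Pi$ preserves $\{x=0\}$, a construction of the present kind is impossible with $\psi$ constant. This is why our volume form, unlike the symplectic form of \cite{An}, is not parallel.

\smallbreak\noindent(iii) The level set $\Delta=1$ is given by $|x|^2t=1-\sigma^2$, an equation of Danielewski type. For real $x$, it consists of two copies of a plane with an action of $\aff(\RR)$, glued along their open orbits, much as in \cite{DGu}. Taking $x$ complex makes the action preserve a volume form. The variable $u$ serves to make it affine, and $v$ serves to provide the lattice $\Lambda$.
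\end{rems}

\section{Quasihomogeneous connections with a parallel volume form}

Before doubling, we observe that $N$ already gives an example in the setting of affine connections.

\begin{thm}\label{connection}
The closed $8$-manifold $N$ carries a real-analytic torsion-free connection, with a parallel volume form, which is quasihomogeneous but not locally homogeneous.
\end{thm}

\begin{proof}
Let $\nabla$ be the standard flat connection of $V$. On $Y$ we define
\[ \varphi=-\tfrac16\,\dif\log\Delta,\qquad \nabla'_XX'=\nabla_XX'+\varphi(X)X'+\varphi(X')X . \]
By (\ref{weight}), the torsion-free connection $\nabla'$ and the volume form
\[ \omega=\Delta^{-3/2}\,\dif\xi_1\wedge\dots\wedge\dif\xi_8 \]
are $K$-invariant, so they descend to $N$. The trace of $\nabla'_X-\nabla_X$ is $9\varphi(X)$. Therefore
\[ \nabla'\omega=\bigl(-\tfrac32\,\dif\log\Delta-9\varphi\bigr)\otimes\omega=0 . \]

Any two points of $\Omega\cap U$ are related by an element of $K$, which maps a small neighbourhood of the first point into $\Omega$. Hence the local automorphisms of $(N,\nabla',\omega)$ are transitive on the image of $\Omega\cap U$, a dense open set.

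We show next that the Ricci tensor does not have constant rank. As $\varphi$ is closed, the curvature of $\nabla'$ is
\[ R'(X,X')X''=Q(X',X'')X-Q(X,X'')X', \]
where
\[ Q=\varphi\otimes\varphi-\nabla\varphi=\frac1{6\Delta}\Bigl(\nabla\dif\Delta-\frac{5}{6\Delta}\,\dif\Delta\otimes\dif\Delta\Bigr). \]
So the Ricci tensor is $7Q$. In linear coordinates,
\[ \Delta=a^2+2a\re(x\bar u)-\bigl(\im(x\bar u)\bigr)^2+b|x|^2 . \]
The two real directions of $v$ always lie in the kernel of $Q$. Since $\partial\Delta/\partial b=|x|^2$ vanishes to second order along $\{x=0\}$, the vector $\partial_b$ also lies in the kernel there. Thus $Q$ has rank at most $5$ on $\{x=0\}$.

Near the point $o\in\Omega\cap U$, write $x=1+x_1+ix_2$, $u=u_1+iu_2$ and $b=1+b_1$. Up to terms of order three,
\[ \Delta=1+(b_1+2x_1)+(a^2+2au_1-u_2^2+x_1^2+x_2^2+2b_1x_1). \]
Hence $6Q$ is given at $o$ by the quadratic form
\[ (2a^2+4au_1)-2u_2^2+2x_2^2+\bigl(-\tfrac43x_1^2+\tfrac23b_1x_1-\tfrac56b_1^2\bigr). \]
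The two binary forms in parentheses have determinants $-4$ and $1$, so the rank is $6$. Therefore $\nabla'$ is not locally homogeneous on $N$.
\end{proof}

\section{Quasihomogeneous metrics on closed manifolds}

We now double the flat connection of \S 4.

\begin{thm}\label{main}
For all $r,s\geq149$ there is a closed connected real-analytic pseudo-Riemannian manifold $(M,g)$ of signature $(r,s)$, with a non-empty closed submanifold $\Sigma$ of codimension two, such that $M\setminus\Sigma$ is an orbit of the pseudogroup of local isometries. In particular, $(M,g)$ is quasihomogeneous but not locally homogeneous.
\end{thm}

\begin{proof}
We first treat the case $r=s=149$, in three steps.

\medskip

{\bf The model.} Apply Theorem \ref{double} to the flat datum of Proposition \ref{datum}, with $G=G_8\times G_9$. We obtain a metric $g_0$ of signature $(148,148)$ on the connected manifold $P=Y\times G$. The group $H=K\times G$ acts on $P$ by isometries, with dense open orbit $P'=U\times G$. The complement of $P'$ is the non-empty set $\{x=0\}$.

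The function $F=|x|^4$ has vanishing $2$-jet along this set. It satisfies condition (i) of Proposition \ref{wave} for the homomorphism
\[ c\bigl(n_{h,l}\,e_\varepsilon\,d_{\tau,\mu},\ \gamma_0\bigr)=|\tau|^2 . \]
That proposition therefore applies to the metric
\begin{equation}\label{metric}
g=\langle\Theta,\Theta\rangle+2\,\dif p\,\dif q+|x|^4\,\dif p^2
\end{equation}
on $Y\times G\times\RR^2$, which has signature $(149,149)$. It shows that the group $H\ltimes\RR^2$ acts by isometries, transitively on $\{x\neq0\}$. It also shows that the nullity space of $g$ is strictly larger on $\{x=0\}$ than on $\{x\neq0\}$.

\medskip

{\bf The compact quotient.} An element of $\Pi$ acts on the plane $(p,q)$ by an integer power of $\operatorname{diag}(\lambda^{-2},\lambda^2)$, and so it preserves $\Lambda_0$. We may thus form the subgroup
\[ \widehat\Pi=\Pi\ltimes\Lambda_0\subset K\ltimes\RR^2 . \]
By Proposition \ref{quotient}, $\widehat\Pi$ acts freely and properly discontinuously on $\Omega\times\RR^2$. The quotient $\widehat N$ is a $T^2$-bundle over $N$, hence a closed manifold.

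By Lemma \ref{lattice}, the group $G$ has a cocompact lattice $\Gamma$. In the action (\ref{action}), $\Gamma$ acts on the factor $G$ from the right, and $\widehat\Pi$ acts on it from the left. These actions commute. It follows that $\widehat\Pi\times\Gamma$ acts freely and properly discontinuously on $\Omega\times G\times\RR^2$, and that
\[ M=(\widehat\Pi\times\Gamma)\backslash(\Omega\times G\times\RR^2) \]
is a fibre bundle over $\widehat N$ with compact connected fibre $G/\Gamma$. Thus $M$ is closed and connected. Since $\widehat\Pi\times\Gamma$ is a subgroup of $H\ltimes\RR^2$, the metric (\ref{metric}) descends to $M$.

\medskip

{\bf The orbits.} Let $\Sigma\subset M$ be the image of $\{x=0\}$. By Proposition \ref{quotient}, it is the preimage of the two poles under a submersion from $M$ onto $S^2$. So it is a non-empty closed submanifold of codimension two.

Take two points of $M\setminus\Sigma$, and lift them to $\Omega\times G\times\RR^2$. Some element of $H\ltimes\RR^2$ maps the first lift to the second. It maps a small neighbourhood of the first lift into the open set $\Omega\times G\times\RR^2$, and hence induces a local isometry of $M$ relating the two given points. On the other hand, no local isometry maps a point of $M\setminus\Sigma$ to a point of $\Sigma$, because the nullity spaces at these points have different dimensions. Therefore $M\setminus\Sigma$ is exactly one orbit.

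\medskip

For general $r$ and $s$, we take the product of $M$ with a flat torus $T$ of signature $(r-149,s-149)$. The local isometries are transitive on $(M\setminus\Sigma)\times T$. The dimension of every nullity space increases by $\dim T$, so this set is again an orbit.
\end{proof}

\begin{rems}
(i) The group $H\ltimes\RR^2$ is connected, and so is $M\setminus\Sigma$. The dense orbit is thus a single orbit of the local Killing fields as well, and the conclusion does not depend on which of the two usual definitions of local homogeneity is adopted.

\smallbreak\noindent(ii) We have not tried to minimize the dimension. Of the $298$ dimensions of the basic example, $288$ come from the group $G$, whose only role is to provide a compact replacement for the second half of the double.
\end{rems}

\end{document}
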